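\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Isometry-invariant geodesics on surfaces]{The number of isometry-invariant geodesics on a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C22, 58E10, 37E40}

\begin{abstract}
We solve the multiplicity problem for Grove's isometry-invariant geodesics in dimension two. An isometry of a closed Riemannian surface has either infinitely many invariant geodesics, or exactly as many as it has for a conformal invariant metric of constant curvature. In particular, three invariant geodesics always force infinitely many. No curvature or nondegeneracy assumption is made, and the isometry need not be homotopic to the identity.
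\end{abstract}

\maketitle

\section{Introduction}

Birkhoff observed that the geodesics of a convex sphere can be followed through their successive crossings of one simple closed geodesic. This turns the geodesic flow into an area-preserving map of an annulus. Franks \cite{Fra92} studied the periodic points of this map, and Bangert \cite{Ban93} treated the metrics for which it is not defined. Together they obtained the following result.

\begin{theorem*}[Bangert--Franks]
Every Riemannian two-sphere has infinitely many closed geodesics.
\end{theorem*}

Grove \cite{Gro73,Gro74} extended the closed geodesic problem to arbitrary isometries. Let $A$ be an isometry of a closed connected smooth Riemannian manifold $(M,g)$. A unit speed geodesic $\delta:\R\to M$ is \emph{$A$-invariant}, with \emph{shift} $\tau>0$, if
\[A\delta(t)=\delta(t+\tau)\quad\text{for all }t\in\R .\]
We identify geodesics with the same image and write $N(A,g)$ for the number of $A$-invariant geodesics. For $A=\mathrm{id}$ this counts closed geodesics. For other isometries it can be finite: a nontrivial rotation of the round sphere has one invariant geodesic, and a nontrivial rotation of a flat torus has none. The problem is to decide when $N(A,g)$ is infinite, and which finite values it can take.

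Grove and Tanaka \cite{GT78,Tan82} proved that $N(A,g)=\infty$ if $M$ is simply connected and the space of $A$-invariant curves has unbounded Betti numbers. This does not cover spheres, for which we refer to the work of Hingston \cite{Hin88} and Rademacher \cite{Rad89}. Mazzucchelli \cite{Maz14,Maz15} and Macarini--Mazzucchelli \cite{MM} obtained infinitely many invariant geodesics for isometries homotopic to the identity, on several classes of manifolds with infinite fundamental group.

In dimension two, Lange \cite{Lan18} extended the Bangert--Franks theorem to orbifolds. However, a closed geodesic of $M/\langle A\rangle$ need not lift to an $A$-invariant one, as the round sphere shows. Liu, Wang and Yan \cite{LWY2} proved that the antipodal map of a positively curved sphere has infinitely many invariant geodesics. Geodesics whose direction is reversed by a reflection pose a different problem, studied by Kang \cite{Kang}.

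In this article we treat all isometries of all closed surfaces.

\subsection{The number of invariant geodesics}
Let $M$ be a closed connected surface. By uniformization, $g$ is conformal to a metric $g_0$ of constant curvature which is preserved by all isometries of $g$. On the sphere this uses that a compact group of conformal maps is conjugate to a subgroup of $O(3)$.

\begin{theorem}\label{thm:main}
For every isometry $A$ of a closed connected Riemannian surface $(M,g)$,
\[N(A,g)=N(A,g_0)\quad\text{or}\quad N(A,g)=\infty .\]
\end{theorem}

As we shall see, $N(A,g_0)$ is finite exactly in the following cases.
\[
\begin{array}{l|l|c}
M & A & N(A,g_0)\\ \hline
\text{sphere} & \text{neither the identity nor the antipodal map} & 1\\
\text{projective plane} & \text{not the identity} & 1\\
\text{torus} & \text{orientation preserving, not a translation} & 0\\
\text{torus} & \text{orientation reversing} & 2\\
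\text{Klein bottle} & \text{not induced by a translation} & 1
\end{array}
\]

\begin{corollary}
An isometry of a closed connected Riemannian surface with three invariant geodesics has infinitely many. Unless the surface is a torus, two suffice.
\end{corollary}

\subsection{Spheres and tori}
Theorem \ref{thm:main} rests on two results. We describe isometries as linear or affine maps by means of $g_0$.

\begin{theorem}\label{thm:sphere}
Let $A$ be an isometry of $(S^2,g)$ with $N(A,g)<\infty$. Then $A\neq\pm\mathrm{id}$, and $A$ has exactly one invariant geodesic, which is closed and embedded.
\end{theorem}

\begin{theorem}\label{thm:torus}
Let $A$ be an isometry of a two-torus with $N(A,g)<\infty$. Then $A$ is not a translation. Moreover, $N(A,g)=0$ if $A$ preserves orientation, and $N(A,g)=2$ if $A$ reverses it.
\end{theorem}

\begin{remark}
Two cases are quoted and not reproved. The identity of $S^2$ is the Bangert--Franks theorem. Translations of the torus are covered by \cite[Theorem 3.1]{Maz15}: if $\pi_1(M)$ is abelian of rank at least two, then every isometry homotopic to the identity has infinitely many invariant geodesics.
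\end{remark}

\begin{remark}
On the sphere we follow Bangert's division into a variational case and a case with a Birkhoff annulus \cite{Ban93}; see also \cite{DMMS}. In the second case, the two orientations of a second invariant geodesic have different rotation numbers, unless $A=\pm\mathrm{id}$. To pass from periodic points to invariant geodesics we compose the return map with $A^{-1}$ and control periods modulo the order of $A$. Liu, Wang and Yan \cite{LWY1} used this device for dynamically convex Reeb flows.

On the torus, an extra invariant geodesic serves as an obstacle. For contractible geodesics this idea is due to Denvir and MacKay \cite{DM98}. In the orientation reversing case we minimize length around one arc of the extra geodesic, in the spirit of Mather's constrained minimizers \cite{Mat93}.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects the tools. Section \ref{sec:waist} contains the variational argument on the sphere. Theorems \ref{thm:sphere}, \ref{thm:torus} and \ref{thm:main} are proved in Sections \ref{sec:sphere}, \ref{sec:torus} and \ref{sec:main}.

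\section{Preliminaries}\label{sec:prelim}

\subsection{Invariant geodesics}
If $A$ has finite order, an invariant geodesic $\delta$ is closed. We write $|\delta|$ for its least period. Its shifts form an arithmetic progression with difference $|\delta|$, and the reversed geodesic is invariant too. In the universal cover or the orientation cover, each lift of an $A$-invariant geodesic is invariant under some lift of $A$.

The next two lemmas are standard.

\begin{lemma}\label{lem:axis}
Let $F$ be an isometry of a complete Riemannian surface, possibly with geodesic boundary. Suppose that $d(x,Fx)$ attains a positive minimum $\tau$. Then there is an $F$-invariant geodesic with shift $\tau$, all of whose subarcs of length $\tau$ are minimizing.
\end{lemma}

\begin{proof}
Join a minimum point $x$ to $Fx$ by a shortest arc, and concatenate the images of this arc under the powers of $F$. Each subarc of length $\tau$ joins a point to its image, so it is minimizing. In particular there are no corners.
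\end{proof}

\begin{lemma}\label{lem:infinite}
Let $A$ be an isometry of infinite order of a closed surface, with $N(A,g)<\infty$. Then the closure of $\langle A\rangle$ contains a circle group $S$, and every invariant geodesic is an orbit of $S$.
\end{lemma}

\begin{proof}
The closure is a compact abelian Lie group of positive dimension, so it contains a circle $S$. This circle permutes the finitely many images of invariant geodesics. Being divisible, it preserves each of them. So an invariant geodesic $\delta$ contains a nonconstant orbit $O$, and the times $t$ with $\delta(t)\in O$ have an accumulation point. There $\delta$ and $O$ have the same tangent line and geodesic curvature. As $O$ has constant geodesic curvature, it is a geodesic, and it coincides with $\delta$.
\end{proof}

\subsection{Curve shortening}
We use Grayson's theorem \cite{Gra89} in the following form.

\begin{theorem}\label{thm:grayson}
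On a closed orientable Riemannian surface, the curve shortening flow deforms a smooth embedded closed curve through embedded curves of nonincreasing length. Either the curve shrinks to a point in finite time, or the flow exists for all time and converges smoothly, along a sequence of times, to an embedded closed geodesic.
\end{theorem}

The flow depends continuously on the initial curve and commutes with isometries. Call an embedded closed curve \emph{$A$-symmetric} if $A$ maps it to itself and preserves its orientation. This property is preserved by the flow, and the limiting geodesics are then $A$-invariant.

Let $X$ be a compact union of complete geodesics. A curve disjoint from $X$ remains disjoint from $X$ under the flow. Indeed, a first contact would be a tangency with a geodesic in $X$, which the strong maximum principle excludes.

\subsection{Annulus homeomorphisms}
Let $f$ be a homeomorphism of the open annulus $\mathbb A=\R/\Z\times(0,\pi)$ which is isotopic to the identity and preserves a smooth area form of finite total area. Fix a lift $\tilde f$ to $\R\times(0,\pi)$. A periodic point has \emph{rotation number} $p/q$ if its lifts satisfy $\tilde f^q(\tilde z)=\tilde z+(p,0)$.

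\begin{theorem}[Franks \cite{Fra88}, Le Calvez \cite{LeC05}]\label{thm:twist}
If $f$ has periodic points with rotation numbers $\rho_1<\rho_2$, then every irreducible fraction $p/q\in(\rho_1,\rho_2)$ is the rotation number of a point of least period $q$.
\end{theorem}

\begin{theorem}[Liu--Wang--Yan {\cite[Theorem 1]{LWY1}}]\label{thm:odd}
If $f$ has one periodic point of odd period, then it has infinitely many.
\end{theorem}

\section{A Bangert type theorem for invariant geodesics}\label{sec:waist}

In this section $A$ is an isometry of $(S^2,g)$ of finite order $m\geq2$, and $N(A,g)<\infty$. We show that no invariant geodesic is a local minimizer of length for all its shifts.

\subsection{Stable sides and waists}\label{subsec:local}
Suppose first that $A$ preserves orientation, and let $\delta$ be an invariant geodesic without conjugate points. The group $\langle A\rangle$ acts faithfully on $\delta$ by translations. Hence it has a generator $B$ with shift $\tau_0=|\delta|/m$, and the shifts of $A$ are multiples of $\tau_0$. In Fermi coordinates $(t,y)$ on an immersed strip around $\delta$, we have $B(t,y)=(t+\tau_0,y)$.

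We describe nearby geodesics by a generating function, as in Aubry--Mather theory \cite{Ban88}. Since $\delta$ has no conjugate points, the following holds for small $\eta>0$. Two points of $\{|y|\leq\eta\}$ whose $t$-coordinates differ by at most $\tau_0$ are joined by a unique geodesic arc close to $\delta$. This arc depends continuously on its endpoints, and it is the unique shortest curve between them in a fixed larger strip.

Let $h(y,y')$ be the length of the arc from $(0,y)$ to $(\tau_0,y')$. The function $h$ is smooth, and $b:=-\partial_1\partial_2h>0$ for small $\eta$. Indeed, $b(0,0)=1/J(\tau_0)$, where $J$ is the normal Jacobi field with $J(0)=0$ and $J'(0)=1$. The broken geodesic through the points $(i\tau_0,y_i)$ is a geodesic if and only if
\begin{equation}\label{eq:EL}
\partial_2h(y_{i-1},y_i)+\partial_1h(y_i,y_{i+1})=0\quad\text{for all }i.
\end{equation}

Put $W(y)=h(y,y)$, so that $W(0)=\tau_0$ and $W'(0)=0$. We have $W''(0)\geq0$: otherwise a periodic normal field, cut off outside a long interval, would have negative index form. Critical points of $W$ give $B$-invariant, hence $A$-invariant, geodesics. After decreasing $\eta$ we may therefore assume that $W'(y)\neq0$ for $0<|y|\leq\eta$.

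We call a side of $\delta$ \emph{stable} if $W$ increases with $|y|$ on that side, and \emph{unstable} otherwise. Reversing $\delta$ transposes $h$ and leaves $W$ unchanged.

\begin{defn}
An invariant geodesic without conjugate points is a \emph{waist} if one of the following holds:
\begin{itemize}
\item[i)] $A$ reverses orientation;
\item[ii)] $A$ preserves orientation, and both sides of the geodesic are stable;
\item[iii)] $A$ preserves orientation, the geodesic is embedded, and one side is stable.
\end{itemize}
\end{defn}

\begin{proposition}\label{prop:waist}
There is no waist.
\end{proposition}

The proof is an equivariant form of Bangert's mountain pass argument \cite{Ban80}, including his method of moving an iterated curve one period at a time. For homological versions of this method, see \cite{BK83,Maz14}.

\subsection{Spaces of polygons}
Let $D$ be either $S^2$ or, if $A$ preserves orientation, a closed disc bounded by an embedded invariant geodesic without conjugate points whose inner side is stable. A \emph{twisted curve} is a piecewise smooth path in $D$ from a point $x$ to $Ax$. We extend it in both directions by the powers of $A$, but its length always means the length from $x$ to $Ax$. On $D^n$ consider
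\[E(x_0,\dots,x_{n-1})=n\sum_{i=0}^{n-1}d(x_i,x_{i+1})^2,\qquad x_n=Ax_0 .\]

Given $\bar\ell$, we take $n$ so large that points of $D$ at distance at most $\bar\ell/\sqrt n$ are joined by a unique short geodesic, which lies in $D$. We work in $\{E<\bar\ell^2\}$. There $E$ is smooth, and each point defines a twisted polygon of length at most $\sqrt E$. The negative gradient flow preserves $D^n$, because the velocity of a vertex is a nonnegative combination of the directions to its neighbours.

The critical points at a level $\ell^2>0$ are the tuples $(\delta(s+i\ell/n))_i$, where $\delta\subset D$ is invariant with shift $\ell$. They form finitely many disjoint circles.

A deformation of twisted curves of length less than $\ell$, continuous in the constant speed parametrization, gives a path in $\{E<\ell^2\}$: take $n$ points equally spaced in arclength. Also, the vertices of a polygon in $\{E<\ell^2\}$ can be slid along it to equally spaced positions without leaving $\{E<\ell^2\}$. Indeed, in terms of their arclength parameters $s_i$, the function $E$ is bounded by the convex function $n\sum(s_{i+1}-s_i)^2$.

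We call a point $x$ with $E(x)=c$ \emph{passable} if it lies in the closure of $\{E<c\}$ and has a neighbourhood which meets only one component of $\{E<c\}$. Every regular point is passable, since the negative gradient flow carries a small connected neighbourhood of it into $\{E<c\}$. We call a critical circle at level $c$ a \emph{strict minimum} if $E>c$ on a neighbourhood of the circle, away from the circle itself.

\begin{lemma}\label{lem:circles}
There is $\ell_0$, independent of $n$, with the following property. Let $Z$ be a critical circle given by a geodesic $\delta$ with shift $\ell\geq\ell_0$. If $\delta$ has no conjugate points, and either $A$ reverses orientation or all sides of $\delta$ lying in $D$ are stable, then $Z$ is a strict minimum. Otherwise all points of $Z$ are passable.
\end{lemma}

\begin{proof}
There are finitely many geodesics $\delta$, so we may fix one.

\emph{Case 1: $\delta$ has conjugate points.} Then $\delta$ lies in the interior of $D$. For large $\ell$, an interval of length $\ell$ supports two normal fields with disjoint supports and negative index form. So the Hessian of $E$ at a point $x\in Z$ has index at least two.

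By the implicit function theorem there are coordinates $(u,v)\in U\times V$ centred at $x$, with $U$ a closed two-dimensional disc and $V$ a ball, such that $E(\cdot,v)$ is strictly concave with its maximum at $u=0$. Shrink $V$ so that $E<\ell^2$ on the connected set $\partial U\times V$. Every point of $U\times V$ with $E<\ell^2$ can be moved radially to this set while $E$ decreases. Hence $x$ is passable.

\emph{Case 2: $\delta$ has no conjugate points and $A$ reverses orientation.} The normal component $u$ of a variation through twisted curves satisfies $u(t+\ell)=-u(t)$. So it vanishes at both ends of some interval of length $\ell$, and its index form is positive unless $u=0$. The Hessian of $E$ is therefore positive definite transversally to $Z$, and $Z$ is a strict minimum.

\emph{Case 3: $\delta$ has no conjugate points and $A$ preserves orientation.} Write $\ell=k\tau_0$, and put
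\[\Phi(y)=\sum_{i\in\Z/k\Z}h(y_i,y_{i+1}).\]
The Hessian of $\Phi$ at $0$ is $W''(0)\sum y_i^2+b(0,0)\sum(y_i-y_{i+1})^2$. Thus, near $0$, the function $\Phi$ is strictly convex on each hyperplane where the mean $\bar y$ of the $y_i$ is constant. By cyclic symmetry, its minimum there is at the constant sequence.

A polygon $\sigma$ close to $Z$ is a graph over the $t$-axis. If $y_i$ is its height at $t=i\tau_0$, then
\begin{equation}\label{eq:chain}
\operatorname{length}(\sigma)\geq\Phi(y)\geq kW(\bar y).
\end{equation}
If all sides lying in $D$ are stable, this gives $\operatorname{length}(\sigma)\geq\ell$, with equality only when $\sigma$ runs along $\delta$. Then $Z$ is a strict minimum.

Suppose that a side lying in $D$ is unstable. Then $\delta$ is in the interior of $D$, and we may assume that the whole strip is. Constant sequences on the unstable side show that $Z$ lies in the closure of $\{E<\ell^2\}$.

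Both inequalities in \eqref{eq:chain} are realized by deformations which do not increase length. For the first, replace longer and longer initial parts of each of the $k$ pieces of $\sigma$ by geodesic arcs. For the second, move $y$ linearly to the constant sequence. If $\sigma$ is shorter than $\ell$, then $\bar y$ lies on an unstable side, and we continue through constant sequences to height $\eta$ or $-\eta$. This proves passability when only one side is unstable.

If both sides are unstable, then $W(\pm\eta)\leq\tau_0-\kappa$ for some $\kappa>0$ independent of $k$. Move $y_1,y_2,\dots,y_k$ from $\eta$ to $-\eta$, one after the other. Throughout,
\[\Phi\leq(k-3)(\tau_0-\kappa)+3\max h ,\]
which is less than $\ell$ for large $k$. So the two constant sequences give the same component of $\{E<\ell^2\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:waist}]
Let $w$ be a waist. Take $D=S^2$ in cases i) and ii), and the disc on the stable side in case iii). Fix a twisted curve $\sigma$ in $D$, and a shift $\ell\geq\ell_0$ of $w$ which exceeds the length of $\sigma$. As $D$ is simply connected, there is a path of twisted curves from $w|_{[0,\ell]}$ to $\sigma$. Choose $\bar\ell$ larger than all their lengths, and then choose $n$.

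We obtain points $x^0,x^1$ in the same component of $\{E<\bar\ell^2\}$, with $E(x^1)<E(x^0)=\ell^2$. By Lemma \ref{lem:circles}, the point $x^0$ lies on a strict minimum.

Let $c$ be the infimum of the numbers $c'$ for which $x^0$ and $x^1$ lie in one component of $\{E\leq c'\}$. A nested intersection of compact connected sets is connected, so $x^0$ and $x^1$ lie in one component $Q$ of $\{E\leq c\}$. A strict minimum at level $c$ is open and closed in $\{E\leq c\}$ and does not contain $x^1$. Hence it misses $Q$. It follows that $c>\ell^2$ and, by Lemma \ref{lem:circles}, that all points of $Q$ at level $c$ are passable.

Each point of $Q$ therefore lies in the closure of exactly one component of $\{E<c\}$, and this component is a locally constant function of the point. So $x^0$ and $x^1$ are joined by a path in $\{E<c\}$. This contradicts the definition of $c$.
\end{proof}

\begin{corollary}\label{cor:annulus}
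There is no $A$-invariant closed annulus bounded by two disjoint embedded closed geodesics such that $A$ acts trivially on its fundamental group.
\end{corollary}

\begin{proof}
Let $\tilde A$ be a lift of $A$ to the universal cover of such an annulus, and let $T$ generate the deck group. Then $\tilde A$ commutes with $T$. So the displacement of $\tilde AT^j$ attains its minimum, and this minimum tends to infinity with $j$.

By Lemma \ref{lem:axis} and finiteness, one invariant geodesic $\delta$ realizes the minimum for infinitely many $j$. It has no conjugate points, since otherwise a long subarc could be shortened by a variation to either side. If $A$ reverses orientation, $\delta$ is a waist.

If $A$ preserves orientation, every side of $\delta$ lying in the annulus is stable, because constant sequences on an unstable side give a smaller displacement. As $\delta$ either lies in the interior or is a boundary component, it is again a waist. This contradicts Proposition \ref{prop:waist}.
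\end{proof}

\section{Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}

Assume that $N(A,g)<\infty$. By the Bangert--Franks theorem, $A\neq\mathrm{id}$. We write $A=R_\alpha$ or $A=R_\alpha\varrho$, where $R_\alpha$ is the rotation by $\alpha$ about the poles and $\varrho$ is the reflection in the equator.

\subsection{Isometries of infinite order}
In this case $g$ is a metric of revolution, and all invariant geodesics are parallels by Lemma \ref{lem:infinite}. If $A=R_\alpha\varrho$, the only parallel preserved by $A$ is the equator. It is a geodesic because $\varrho$ is an isometry, and we are done.

Let $A=R_\alpha$ and $g=dr^2+u(r)^2d\vartheta^2$. The invariant geodesics correspond to the critical points of $u$, which are therefore finite in number. Suppose that there are at least two, and let $r_1$ be one with the smallest critical value $c_1$. It is not a local maximum, since between two strict local maxima there is a lower critical value. So $u>c_1$ on one side of $r_1$.

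For $0<c<c_1$ the set $\{u>c\}$ is an interval with regular endpoints. A geodesic with Clairaut constant $c$ oscillates in this interval, and in one oscillation $\vartheta$ advances by
\[\Delta(c)=2\int_{\{u>c\}}\frac{c\,dr}{u\sqrt{u^2-c^2}} .\]
The function $\Delta$ is continuous. Since $u-c_1=O((r-r_1)^2)$, Fatou's lemma gives $\Delta(c)\to\infty$ as $c\to c_1$. Hence $\Delta(c)\equiv\alpha\pmod{2\pi}$ for some $c$. This gives an invariant geodesic which is not a parallel, a contradiction.

\subsection{An invariant Birkhoff annulus}
From now on $A$ has finite order $m\geq2$.

\begin{lemma}\label{lem:equator}
There is an embedded invariant closed geodesic $\gamma$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:grayson} it suffices to find an $A$-symmetric curve which does not shrink to a point. If $A$ reverses orientation, it exchanges the two sides of every $A$-symmetric curve. Such a curve bisects the area and cannot shrink, so we take the round equator.

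If $A$ is a rotation, a symmetric curve can only shrink to a pole. Once it lies in a small convex ball around a pole, it stays there and shrinks to that pole. So the round parallels shrinking to the north pole, and those shrinking to the south pole, form two disjoint nonempty open sets. By connectedness, some parallel belongs to neither.
\end{proof}

Let $H^+$ and $H^-$ be the two open discs bounded by $\gamma$.

\begin{lemma}\label{lem:return}
Neither $H^+$ nor $H^-$ contains a geodesic $\xi:[0,\infty)\to S^2$.
\end{lemma}

\begin{proof}
Suppose that $\xi$ lies in $H=H^\pm$.

\emph{Step 1: $\xi$ does not accumulate on $\gamma$.} Otherwise, since $\xi$ never crosses $\gamma$, its tangent vectors accumulate on vectors tangent to $\gamma$. If $\gamma$ has conjugate points, every nonzero normal Jacobi field changes sign within a bounded time. Then all geodesics close to $\gamma$ meet it within a bounded time, a contradiction.

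If $\gamma$ has no conjugate points, Proposition \ref{prop:waist} shows that $A$ preserves orientation and both sides of $\gamma$ are unstable. We use the notation of Section \ref{subsec:local}, with $y>0$ in $H$. For consecutive positive heights on a geodesic, \eqref{eq:EL} gives
\begin{equation}\label{eq:concave}
\int_{y_{i+1}}^{y_i}b(y_i,s)\,ds-\int_{y_i}^{y_{i-1}}b(s,y_i)\,ds=-W'(y_i)>0 .
\end{equation}
In particular, $y_{i-1}\geq y_i$ implies $y_i>y_{i+1}$.

Take three consecutive very small heights on $\xi$. Reversing the direction of travel if necessary, we find consecutive heights $y_0>y_1$. Follow the geodesic in this direction. Until it meets $\gamma$ the heights keep decreasing, so it stays closer to $\gamma$ than the point $\xi(0)$, and remains a part of $\xi$.

Put $d_i=y_i-y_{i+1}$, and let $C$ be a Lipschitz constant of $\log b$. By \eqref{eq:concave},
\[d_ie^{Cd_i}>d_{i-1}e^{-Cd_{i-1}} .\]
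As long as the heights are positive we have $\sum d_i\leq\eta$, and hence $d_i\geq d_0e^{-2C\eta}$. So the heights cannot stay positive, and $\xi$ meets $\gamma$. This is a contradiction.

\emph{Step 2.} Let $A'=A$ if $A$ preserves orientation, and $A'=A^2$ otherwise. Let $X$ be the union of the images of the limit set of $\xi$ under the powers of $A'$. By Step 1, $X$ is a compact subset of $H$. It is a union of complete geodesics.

There is an $A'$-symmetric curve in $H$ which is a graph over $\gamma$, arbitrarily close to $\gamma$, and shorter than $\gamma$. If $\gamma$ has conjugate points, the lowest periodic eigenvalue of the Jacobi operator is negative. We push $\gamma$ along the positive eigenfunction, which is $A'$-invariant. If $\gamma$ has no conjugate points, we take the broken geodesic of a small constant height and round its corners equivariantly.

This curve separates $X$ from $\gamma$, and it continues to do so under curve shortening. So it cannot shrink to a point. We get an embedded $A'$-invariant closed geodesic $w\subset\overline H$. It is shorter than $\gamma$, hence disjoint from $\gamma$. If $A$ preserves orientation, the annulus between $\gamma$ and $w$ contradicts Corollary \ref{cor:annulus}. If $A$ reverses orientation, so does the annulus between $w$ and $Aw$, whose core is $\gamma$.
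\end{proof}

Let $\Sigma^\pm$ be the set of unit vectors based on $\gamma$ which point into $H^\pm$. We identify both sets with $\mathbb A$ by coordinates $(s,\theta)$, where $\gamma(s|\gamma|)$ is the base point and $\theta\in(0,\pi)$ is the angle with $\dot\gamma$. By Lemma \ref{lem:return}, following a geodesic to its next crossing with $\gamma$ defines a diffeomorphism $\varphi$ of $\Sigma^+\sqcup\Sigma^-$. Its restrictions $\varphi_\pm:\Sigma^\pm\to\Sigma^\mp$ preserve the form $\sin\theta\,ds\wedge d\theta$.

The map $v\mapsto-v$ is given by $I(s,\theta)=(s,\pi-\theta)$. We use the same formula on the universal cover, where we also put $T(s,\theta)=(s+1,\theta)$.

\begin{lemma}\label{lem:lift}
The maps $\varphi_\pm$ are isotopic to the identity of $\mathbb A$. Each has a unique lift $\tilde\varphi_\pm$ with $(I\tilde\varphi_\pm)^2=T$.
\end{lemma}

\begin{proof}
The map $I\varphi_\pm$ sends the initial vector of a chord of $H^\pm$ to the initial vector of the reversed chord. It is an orientation reversing involution. It has no fixed point, because no geodesic arc equals its own reverse.

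If it fixed the two ends of $\mathbb A$, it would extend to an orientation reversing involution of the sphere with exactly two fixed points. But the fixed set of such an involution is empty or a circle \cite{CK94}. So $I\varphi_\pm$ exchanges the ends. Thus $\varphi_\pm$ preserves the ends and the orientation, and is isotopic to the identity.

For any lift we have $(I\tilde\varphi_\pm)^2=T^j$ for some $j$, and composing the lift with $T$ adds $2$ to $j$. The value $j=0$ cannot occur, since every involution of the plane has a fixed point. Hence $j$ is odd, and exactly one lift has $j=1$.
\end{proof}

\subsection{A second invariant geodesic}
The isometry $A$ acts on $\Sigma^+\sqcup\Sigma^-$ by $(s,\theta)\mapsto(s+\beta,\theta)$ for some $\beta\in[0,1)$, and it commutes with $\varphi$. It exchanges $\Sigma^+$ and $\Sigma^-$ exactly when it reverses orientation. By the uniqueness in Lemma \ref{lem:lift}, the lift of $A$ given by the same formula commutes with $\tilde\varphi$.

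Suppose that $\delta$ is an invariant geodesic different from $\gamma$. It crosses $\gamma$, and so defines an orbit $z_i=(s_i,\theta_i)$ of $\tilde\varphi$. Invariance means that, for some $n\geq1$ and $j\in\Z$,
\[z_{i+n}=z_i+(\beta+j,0)\quad\text{for all }i.\]
Here $n$ is even if $A$ preserves orientation, and odd otherwise. The mean advance of $s$ per crossing is $\nu=(\beta+j)/n$. By Lemma \ref{lem:lift}, the sequence $T^iIz_{-i}$ is an orbit of $\tilde\varphi$ which represents the reversed geodesic. Its mean advance is $1-\nu$.

Put $e=2$ if $A$ preserves orientation and $e=1$ otherwise, and define
\[f=A^{-1}\varphi^e:\Sigma^+\to\Sigma^+ .\]
This map preserves area and is isotopic to the identity. The two orientations of $\delta$ give periodic points of $f$ with rotation numbers $e\nu-\beta$ and $e(1-\nu)-\beta$. Conversely,
\begin{equation}\label{eq:mod}
f^q(z)=z\ \text{ and }\ q\equiv1\pmod m\quad\Longrightarrow\quad\varphi^{eq}(z)=Az ,
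\end{equation}
so that the geodesic through $z$ is invariant. A closed geodesic has only finitely many tangent vectors in $\Sigma^+$. Hence only finitely many points $z$ satisfy the hypothesis of \eqref{eq:mod} for some $q$.

Suppose that $\nu\neq1/2$. Then the two rotation numbers differ. For every large $i$, the interval between them contains a fraction $p/q$ with $q=(m+1)^i$ and $p\equiv1\pmod{m+1}$. Theorem \ref{thm:twist} gives a point of least period $q$ for each such $i$, a contradiction.

So $\nu=1/2$, that is, $\beta\equiv n/2\pmod1$. If $A$ preserves orientation, then $\beta=0$ and $A=\mathrm{id}$, which is excluded. If $A$ reverses orientation, then $\beta=1/2$. Thus $A$ is an involution without fixed points, so $A=-\mathrm{id}$ and $m=2$. Now $\delta$ gives a fixed point of $f^n$ with $n$ odd. By Theorem \ref{thm:odd}, $f$ has infinitely many points of odd period, again a contradiction.

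We have shown that $\gamma$ is the only invariant geodesic.

\subsection{The antipodal map}
It remains to exclude $A=-\mathrm{id}$. In that case, Lemma \ref{lem:axis} and the uniqueness of $\gamma$ show that the minimal displacement of $A$ is $|\gamma|/2$, and that it is realized only by arcs of $\gamma$.

By the Arzel\`a--Ascoli theorem, an oriented $A$-symmetric curve of length close to $|\gamma|$ is uniformly close, in a constant speed parametrization, to $\gamma$ or to its reverse. So for small $\varepsilon$ the oriented $A$-symmetric curves of length less than $|\gamma|+\varepsilon$ form two disjoint open sets, which are exchanged by reversal.

Every oriented round great circle is $A$-symmetric. Under curve shortening it cannot shrink to a point, so its length tends to $|\gamma|$. It therefore enters one of the two open sets and stays there. Which set it enters depends locally constantly on the circle. But the oriented great circles form a connected family which is closed under reversal. This contradiction completes the proof of Theorem \ref{thm:sphere}. \qed

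\section{Proof of Theorem \ref{thm:torus}}\label{sec:torus}

Write the torus as $\R^2/\Lambda$, so that the lifts of $A$ are Euclidean isometries. Lengths, angles and geodesics refer to the lift of $g$. Assume that $N(A,g)<\infty$. By \cite[Theorem 3.1]{Maz15}, $A$ is not a translation.

\subsection{Orientation preserving isometries}
Every lift of $A$ is a nontrivial rotation of finite order. Suppose that a geodesic $\delta\subset\R^2$ is invariant under a lift $F$. Then $\delta$ is closed. For $v\in\Lambda$ put
\[X_v=\bigcup_iF^i(\delta+v).\]
This is a finite union of closed geodesics, and its diameter tends to infinity with $|v|$.

Apply curve shortening to a large round circle which is centred at the fixed point of $F$ and surrounds $X_v$. The evolving curve is $F$-symmetric, surrounds $X_v$, and has bounded length. So it stays in a bounded region, which embeds in a finite cover of the torus, and it does not shrink to a point.

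Theorem \ref{thm:grayson} gives an embedded $F$-invariant closed geodesic bounding a closed disc which contains $X_v$. These geodesics have unbounded diameters, so they project to infinitely many $A$-invariant geodesics. This contradiction shows that $N(A,g)=0$.

\subsection{Orientation reversing isometries}\label{subsec:glide}
Choose coordinates in which the linear part of $A$ is $(x,y)\mapsto(x,-y)$. Since this map preserves $\Lambda$, the horizontal translations in $\Lambda$ form an infinite cyclic group $\langle T\rangle$, and $\Lambda$ projects onto a discrete subgroup $a\Z$ of the $y$-axis.

The lifts of $A$ are reflections or glide reflections. Their axes are the lines $y\in y_0+\frac a2\Z$, for some $y_0$, and they form two classes modulo $\Lambda$. If $F$ is one lift with axis $L$, then the lifts with axis $L$ are the maps $FT^j$.

If $A$ has infinite order, Lemma \ref{lem:infinite} shows that the invariant geodesics are horizontal circles. Only the two circles given by the axes are preserved by $A$. Both are geodesics, since they are fixed by a reflection in the closure of $\langle A\rangle$. So $N(A,g)=2$. From now on $A$ has finite order.

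\begin{lemma}\label{lem:line}
For each axis $L$ there is a geodesic $w_L$, all of whose subarcs are minimizing, on which $T$ and all lifts of $A$ with axis $L$ act by translations.
\end{lemma}

\begin{proof}
The displacement of $FT^j$ is $T$-invariant and tends to infinity with $|y|$. So it attains its minimum, and this minimum tends to infinity with $j$. Among the geodesics given by Lemma \ref{lem:axis}, infinitely many have the same image in the torus. These are translates of each other. Hence any one of them, say $w$, is minimizing on every subarc.

The rest is Hedlund's argument \cite{Hed32}. As $A$ has finite order, $w$ is preserved by $T^k$ for some $k\geq1$, and so is $Tw$. Two distinct minimizing lines meet at most once. So if $Tw\neq w$, periodicity shows that they are disjoint. Then $Tw,T^2w,\dots$ all lie strictly on the same side of $w$, which contradicts $T^kw=w$. Thus $Tw=w$, and the lemma follows.
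\end{proof}

\begin{proposition}\label{prop:hump}
Up to parametrization, $w_L$ is the only geodesic which is invariant under a lift of $A$ with axis $L$.
\end{proposition}

\begin{proof}
Write $w=w_L$, oriented so that $Tw(s)=w(s+\ell)$ with $\ell>0$. The lifts with axis $L$ exchange the two sides of $w$. Their positive shifts on $w$ form a progression $\mathcal S$ with difference $\ell$.

Suppose that another geodesic is invariant under one of these lifts. It crosses $w$ transversally at infinitely many times. Let $\zeta$ be its arc between two consecutive crossings. Call the endpoints $w(s_1)$ and $w(s_2)$, with $s_1\leq s_2$, and let $H$ be the open side of $w$ which contains the interior of $\zeta$.

The arc $\zeta$ has at most finitely many self-intersections, all transverse. Let $\Omega$ be the completion, in its path metric $d_\Omega$, of the unbounded component of $H\setminus\zeta$. It is a surface bounded by a geodesic polygon whose interior angles are less than $\pi$. Its sides are subarcs of $\zeta$ and the two half-lines $w((-\infty,s_1])$ and $w([s_2,\infty))$. Hence shortest paths in $\Omega$ are geodesics of $g$. In particular, $d_\Omega=d$ whenever $d_\Omega$ is less than the injectivity radius.

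For large $\tau\in\mathcal S$, put
\[\epsilon(\tau)=\min_{s_2-\tau\leq s\leq s_1}d_\Omega\bigl(w(s),w(s+\tau)\bigr)-\tau ,\]
where the two points are taken on the first and the second half-line respectively. Since $w$ is minimizing, $\epsilon(\tau)\geq0$. Let $\sigma_\tau$ be a shortest path realizing the minimum. It is too long to be a subarc of $\zeta$, and it is not contained in either half-line. So it meets $\partial\Omega$ only at its endpoints. Let $\theta_-(\tau),\theta_+(\tau)\in(0,\pi)$ be the angles which its initial and final velocities make with $\dot w$.

We claim that $\theta_\pm(\tau)\to0$. Adding a segment of $w$ of length $\ell$ at either end of $\sigma_\tau$ gives a competitor for $\tau+\ell$. Hence $\epsilon(\tau+\ell)\leq\epsilon(\tau)$. If the angle at that end is at least $\theta>0$, then the competitor has a corner. Cutting it saves a length $\kappa(\theta)>0$ which does not depend on $\tau$, because the metric is periodic and $d_\Omega=d$ at short distances. In that case
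\[\epsilon(\tau+\ell)\leq\epsilon(\tau)-\kappa(\theta).\]
Since $\epsilon\geq0$, this happens for only finitely many $\tau$. The claim follows.

If the minimum is attained at $s=s_1$ or at $s=s_2-\tau$, then $\theta_-$ or $\theta_+$ is bounded below by a positive constant, because $\zeta$ is transverse to $w$. So for large $\tau$ the minimum is attained at an interior value of $s$. Moving both endpoints along $w$, the first variation formula gives $\cos\theta_+=\cos\theta_-$.

Let $F$ be the lift with axis $L$ and shift $\tau$ on $w$. Since $F$ exchanges the sides of $w$, it maps the initial velocity of $\sigma_\tau$ to the final velocity. So the arcs $F^i\sigma_\tau$ fit together to form an $F$-invariant geodesic.

In the torus we obtain $A$-invariant closed geodesics which cross the projection of $w$ at arbitrarily small nonzero angles. Finitely many closed geodesics cannot do this, a contradiction.
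\end{proof}

The geodesic $w_L$ determines $L$. Indeed, the product of two lifts with different axes is a nonhorizontal translation, which cannot preserve $w_L$. By Proposition \ref{prop:hump} we also have $w_{L+v}=w_L+v$ for $v\in\Lambda$. So $L\mapsto w_L$ induces a bijection between the two classes of axes and the $A$-invariant geodesics. This proves Theorem \ref{thm:torus}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The sphere and the torus}
An element of $O(3)$ other than $\pm\mathrm{id}$ preserves exactly one plane through the origin together with its orientation. So it has exactly one invariant great circle. A nontrivial Euclidean rotation translates no line along itself, a reflection translates none by a positive amount, and a glide reflection translates only its axis. This gives the values of $N(A,g_0)$ in the table, and Theorem \ref{thm:main} follows from Theorems \ref{thm:sphere} and \ref{thm:torus}.

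\subsection{The projective plane and the Klein bottle}
Let $\iota$ be the deck involution of the orientation cover. Let $A_+$ be the orientation preserving lift of $A$, and put $A_-=\iota A_+$. Both lifts commute with $\iota$. The $A$-invariant geodesics are the projections of the $A_+$-invariant and the $A_-$-invariant ones. So $N(A,g)$ is finite if and only if $N(A_+,g)$ and $N(A_-,g)$ are. Assume that this is the case.

For the projective plane, Theorem \ref{thm:sphere} shows that $A\neq\mathrm{id}$ and that $A_+$ and $A_-$ each have one invariant geodesic, which is embedded. The involution $\iota$ maps the geodesic of $A_+$ to itself. Having no fixed point, it preserves the orientation of this circle. So this geodesic is also the geodesic of $A_-$, and $N(A,g)=1$.

For the Klein bottle, we may write $\Lambda=a_1\Z\times a_2\Z$ and $\iota(x,y)=(-x,y+a_2/2)$. The linear part of $A_+$ commutes with that of $\iota$, so it is $\pm\mathrm{id}$. By Theorem \ref{thm:torus}, $A_+$ is a half-turn without invariant geodesics. Then $A_-$ is an involution with linear part $(x,y)\mapsto(x,-y)$. Its axes are spaced $a_2/2$ apart, so $\iota$ exchanges their two classes. By the bijection of Section \ref{subsec:glide} and Proposition \ref{prop:hump}, $\iota$ exchanges the two $A_-$-invariant geodesics. Again $N(A,g)=1$.

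For isometries of these two types, $N(A_\pm,g_0)$ are finite. The same arguments therefore give $N(A,g_0)=1$.

\subsection{Negative Euler characteristic}
Here $A$ has finite order, and a classical argument gives $N(A,g)=\infty$. Write $(M,g_0)=\mathbb H^2/\Pi$, and let $F$ be a lift of $A$.

Let $P,Q\in\Pi$ be hyperbolic translations with attracting and repelling fixed points $P^\pm,Q^\pm$, such that $P^+\neq Q^-$ and $F(Q^+)\neq P^-$. For large $n$, the lift $P^nFQ^n$ of $A$ is a hyperbolic translation or a glide reflection, and the endpoints of its axis tend to $Q^-$ and $P^+$. Such pairs $(Q^-,P^+)$ are dense. So the axes of lifts of $A$ are dense in the space of hyperbolic geodesics.

Each of these axes projects to a closed $g_0$-geodesic, so its $\Pi$-orbit is closed and discrete. Hence the axes fall into infinitely many $\Pi$-orbits.

For each such lift, the $g$-displacement tends to infinity with the distance from the axis, so it attains a positive minimum. Lemma \ref{lem:axis} gives an invariant $g$-geodesic, which has the same endpoints at infinity as the axis. Axes in different $\Pi$-orbits therefore give different $A$-invariant geodesics of $g$. This applies to $g_0$ as well, and completes the proof of Theorem \ref{thm:main}. \qed

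\end{document}
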